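\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qtn}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A sharp converse theorem for the automorphic bootstrap on an arbitrary group}
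\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adve proved that every solution with discrete spectrum of the bootstrap equations for $\PSL_2(\R)$ comes from a compact hyperbolic orbifold. We prove this converse theorem for every connected semisimple Lie group $G$ with finite center, including $\PGL_2(\C)$, and give a version for every second countable locally compact group. Discreteness is replaced by a weaker hypothesis, which we show to be optimal: the essential spectrum of the Laplacian must begin above the bottom of the spectrum of $G/K$. We also prove that the bounds obtained from finitely many crossing equations converge to the truth in this range.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Description of main theorems and earlier work}

Let $\Gamma$ be a cocompact lattice in a Lie group $G$. Multiplication of functions on $\Gamma\backslash G$ is commutative, associative and equivariant. In a basis of automorphic forms, these properties become linear and quadratic equations for the triple products. Methods from the conformal bootstrap turn the equations into nearly sharp eigenvalue bounds for hyperbolic surfaces \cite{KMP,Bon} and $3$-manifolds \cite{BMP}.

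For $G=\PSL_2(\R)$, Adve \cite[Theorems 1.8 and 1.19]{Adve} proved that every solution with discrete spectrum comes from a cocompact lattice. We know of no other existence theorem of this kind; the inverse results for triple products in \cite{SS,GS} start from a given manifold. Adve's work leaves three questions.

\begin{qtn}\label{q:groups}
Does the converse theorem hold for other groups?
\end{qtn}

This is asked for semisimple groups in \cite[Remark 1.12]{Adve}. As noted there, the case $G=\PGL_2(\C)$ settles \cite[Open Problem 8.1]{BMP}.

\begin{qtn}\label{q:discrete}
How much of the discreteness hypothesis is needed?
\end{qtn}

Some of it is needed, because of infinite towers of covers \cite[Remark 1.30]{Adve}. On the other hand, the linear programs used in practice make no use of discreteness.

\begin{qtn}\label{q:finite}
Do the bounds given by finitely many crossing equations converge to the optimal bounds as more equations are added?
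\end{qtn}

This possibility is raised in \cite[Remark 6.7]{Adve}. Theorems \ref{thm:semisimple}, \ref{thm:general} and \ref{thm:sharp} answer the first two questions. Theorem \ref{thm:finite} answers the third above the threshold found in the second, which is $\frac14$ for surfaces.

From \cite{Adve} we take the notion of a multiplicative representation, its $L^4$ and $L^\infty$ norms, and the plan of proving an $L^\infty$ bound and then applying Gelfand duality. The $L^\infty$ bound there rests on recurrences for the raising operator of $\mathfrak{sl}_2$. Ours rests on a positivity argument that uses no structure theory, and we do not assume the result for $\PSL_2(\R)$.

\subsection{Multiplicative representations and the first main theorem}

Groups are second countable and locally compact. Hilbert spaces and unitary representations $(\pi,\H)$ are real. If $G$ is a Lie group, we fix a basis $X_1,\dots,X_N$ of its Lie algebra $\g$ and put $L=-\sum X_i^2$.

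\begin{defn}[Equivariant product]\label{def:product}
A \emph{product} on $\H$ is a symmetric bilinear map $\D\times\D\to\H$, where $\D\subseteq\H$ is a dense subspace, such that $\ip{ab}{c}$ and $\ip{ab}{cd}$ are symmetric in all of their arguments. The symmetry of $\ip{ab}{cd}$ is called \emph{crossing}. The product is \emph{equivariant} if one of the following holds.
\begin{itemize}
\item[(E1)] $\D$ is $G$-invariant and $g(ab)=(ga)(gb)$ for all $g\in G$.
\item[(E2)] $G$ is a connected Lie group, $\D\subseteq\H^\infty$ is a $\g$-module generated by eigenvectors of $L$, and $\ip{Xa}{bc}+\ip{Xb}{ac}+\ip{Xc}{ab}=0$ for all $X\in\g$.
\end{itemize}
\end{defn}

\begin{defn}[Multiplicative representation]
A \emph{multiplicative representation} is a unitary representation with an equivariant product and a unit vector $\one\in\D$ such that $\one a=a$ and $\H^G=\R\one$. It is \emph{homogeneous} if there are a closed cocompact subgroup $H$, an invariant probability measure on $H\backslash G$, and an isomorphism $\H\simeq L^2(H\backslash G)$ under which the product is pointwise multiplication.
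\end{defn}

These definitions include no hypothesis on the spectrum.

In this paper \emph{semisimple} means connected semisimple with finite center. For such $G$, fix a maximal compact subgroup $K$ with Cartan involution $\theta$, and a positive multiple $B_0$ of the Killing form. Take the $X_i$ orthonormal for $-B_0(\cdot,\theta\,\cdot)$. Then $L=\Delta+2\Delta_K$, where $\Delta$ is the Casimir of $G$ and $\Delta_K\geq0$ is that of $K$. On $\H^K$ we have $L=\Delta$. Let $\lambda_*$ be the bottom of the spectrum of the Laplacian on $L^2(G/K)$. For hyperbolic $d$-space of curvature $-1$, it is $(d-1)^2/4$.

\begin{exmp}\label{ex:fin}
Let $G$ be semisimple and let $\H$ have \emph{countable spectrum}, meaning that it is a countable direct sum of irreducibles. Fix such a decomposition, and let $\H^{\fin}$ be the span of the $K$-finite vectors of the summands. It is a $\g$-module spanned by eigenvectors of $L$, so it is an admissible domain in (E2). We say that $\H$ has \emph{discrete spectrum} if $L$ has compact resolvent. For $\PSL_2(\R)$ this is the setting of \cite{Adve}; see Remark \ref{rem:complex}.
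\end{exmp}

\begin{thm}[Converse theorem for semisimple groups]\label{thm:semisimple}
Let $\H$ be a multiplicative representation of a semisimple group $G$. Suppose that for some $\varepsilon>0$, the spectral subspace of $\Delta$ on $\H^K$ for the interval $[0,\lambda_*+\varepsilon]$ is finite-dimensional. Then $\H$ is homogeneous. If $G$ is simple and noncompact and $\dim\H>1$, then $\H\simeq L^2(\Gamma\backslash G)$ for a cocompact lattice $\Gamma$.
\end{thm}

This applies whenever $\H$ has discrete spectrum. It is a special case of our first main theorem. Write $\lambda_G$ for the left regular representation and $\|\cdot\|_{\ess}$ for the norm modulo compact operators. A \emph{test density} is a function $\varphi\in C_c(G)$ such that $\varphi\,dg$ is a symmetric probability measure.

\begin{thm}[Converse theorem for all groups]\label{thm:general}
For a multiplicative representation $\H$ of $G$, the following are equivalent.
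\begin{enumerate}
\item[(i)] $\H$ is homogeneous.
\item[(ii)] $\pi(\varphi)$ is compact for every $\varphi\in C_c(G)$.
\item[(iii)] $\|\pi(m)\|_{\ess}<\|\lambda_G(m)\|$ for some symmetric probability measure $m$ on $G$.
\end{enumerate}
These conditions hold automatically if $\D\supseteq\pi(\varphi)\H$ for some test density $\varphi$, and in particular if $G$ is a Lie group and $\D=\H^\infty$.
\end{thm}

When $\H$ is already known to come from a measure-preserving action, (iii)$\Rightarrow$(i) is an inequality of Alon--Boppana type. Such inequalities are known for discrete groups \cite{DG}, and for locally compact groups under additional hypotheses \cite{PP}. Here there is no space to begin with, and if (iii) is relaxed to equality there may be none.

\begin{thm}[The threshold is sharp]\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item Every noncompact $G$ has a multiplicative representation in which $\one^\perp$ is contained in a multiple of $\lambda_G$, and which is not isomorphic to $L^2$ of any probability space with the pointwise product.
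\item $\PSL_2(\R)$ has a non-homogeneous multiplicative representation with countable spectrum and $\D=\H^{\fin}$, such that the essential spectrum of $\Delta$ on $\H^K$ lies in $[\frac14,\infty)$.
\end{enumerate}
\end{thm}

\subsection{The bootstrap equations and the second main theorem}

Let $G$ be semisimple, and let $\H$ have countable spectrum with $\H^G=\R\one$. Choose an orthonormal basis $\psi_0=\one,\psi_1,\dots$ whose span is $\H^{\fin}$, and write $X\psi_i=\sum_\ell A^X_{i\ell}\psi_\ell$. The \emph{bootstrap equations} for a totally symmetric real array $C_{ijk}$ are
\begin{gather}
C_{0jk}=\delta_{jk},\tag{B1}\label{B1}\\
\sum_\ell\big(A^X_{i\ell}C_{\ell jk}+A^X_{j\ell}C_{i\ell k}+A^X_{k\ell}C_{ij\ell}\big)=0\qquad(X\in\g),\tag{B2}\label{B2}\\
\sum_\ell C_{ij\ell}C_{i'j'\ell}=\sum_\ell C_{ii'\ell}C_{jj'\ell},\tag{B3}\label{B3}
\end{gather}
with absolute convergence in \eqref{B3}. For $\PSL_2(\R)$ these are the equations (HB1)--(HB6) of \cite{Adve}, written in a real basis.

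Taking $(i',j')=(i,j)$ in \eqref{B3} shows that $\psi_i\psi_j:=\sum_\ell C_{ij\ell}\psi_\ell$ lies in $\H$. The equations then say that $\H$ is a multiplicative representation of type (E2). So Theorem \ref{thm:semisimple} gives the following.

\begin{cor}
If $\H$ satisfies the spectral hypothesis of Theorem \ref{thm:semisimple}, then every solution has the form $C_{ijk}=\int_{H\backslash G}\psi_i\psi_j\psi_k$ for some isomorphism $\H\simeq L^2(H\backslash G)$ with $H$ closed and cocompact.
\end{cor}

Thus the conditions $\lambda_r\to\infty$ and $k_r\to\infty$ in \cite[Theorem 1.19]{Adve} may be replaced by $\liminf\lambda_r>\frac14$.

Now let $\H$ have discrete spectrum. Call the basis \emph{adapted} if each $\psi_i$ lies in a $K$-isotypic subspace and $L\psi_i=\mu_i\psi_i$ with $0=\mu_0\le\mu_1\le\cdots$. Put $\mu_i=\infty$ for $i\ge\dim\H$. Let $\lambda_1(\H)$ be the least nonzero eigenvalue of $\Delta$ on $\H^K$, or $\infty$ if there is none. A \emph{word} is a monomial $W=X_{i_1}\cdots X_{i_n}$, and its length is $|W|=n$.

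\begin{defn}[Solution of level $n$]
Let $I_n$ be the finite set of $\ell$ such that $\psi_\ell$ occurs in $W\psi_i$ for some $i\le n$ and $|W|\le n$. A \emph{solution of level $n$} consists of $\H$ as above, an adapted basis, and a symmetric array that satisfies \eqref{B1}--\eqref{B3} for $i,j,i',j'\in I_n$ and all $k$.
\end{defn}

\begin{thm}[Convergence of solutions of finite level]\label{thm:finite}
Let $G$ be semisimple and let $\H_n$ be a solution of level $n$ for each $n$. Assume that either
\begin{enumerate}
\item[(a)] $\inf_n\lambda_1(\H_n)>\lambda_*$, or
\item[(b)] $\inf_n\lambda_1(\H_n)>0$, and $\inf_n\mu_i(\H_n)\to\infty$ as $i\to\infty$.
\end{enumerate}
Then there is a homogeneous representation $L^2(H\backslash G)$ with an adapted basis such that, along a subsequence, the eigenvalues $\mu_i$, the $K$-types of the $\psi_i$, and the numbers $A^X_{ij}$ and $C_{ijk}$ of $\H_n$ converge to those of $L^2(H\backslash G)$.
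\end{thm}

The limit may be one-dimensional, in which case the assertion is that $\mu_1(\H_n)\to\infty$.

\begin{cor}\label{cor:bounds}
\leavevmode
\begin{enumerate}
\item Fix $\H$ with discrete spectrum and $\H^G=\R\one$, and an adapted basis. Then $\H$ is isomorphic to some $L^2(H\backslash G)$ with $H$ cocompact if and only if it carries a solution of every finite level.
\item Let $G=\PSL_2(\R)$. Prescribe either a topological type of compact hyperbolic $2$-orbifold, or the existence of a holomorphic form of a given weight. Let $b$ be the supremum of $\lambda_1$ over such orbifolds. Let $b_n$ be its supremum over the solutions of level $n$ whose discrete series multiplicities obey the same prescription. If $b\ge\frac14$, then $b_n$ decreases to $b$.
\end{enumerate}
\end{cor}

For example, the bounds of level $n$ in genus $2$ converge to the true supremum of $\lambda_1$.

\subsection{Technical remarks}

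\begin{rem}[Real and complex coefficients]\label{rem:complex}
In \cite{Adve} the scalars are complex, and a conjugation is part of the axioms. The formal computations in \cite[Section 9]{Adve} show that it is an antiunitary involution that fixes $\one$ and commutes with the product and with $\g$. By Lemma \ref{lem:core} it commutes with $G$. Its fixed vectors form a multiplicative representation in our sense. Hence Theorem \ref{thm:semisimple} contains \cite[Theorem 1.8]{Adve}. We do not need the axiom that products are smooth.
\end{rem}

\begin{rem}[What is not proved]
Theorem \ref{thm:finite} gives no rate of convergence. It uses mixed correlators with unknown external eigenvalues, so it says nothing about the convergence of the single-correlator linear programs in \cite{KMP}. We also do not know whether, for semisimple $G$, every multiplicative representation with countable spectrum comes from a probability space.
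\end{rem}

\subsection{Organization and notation}

Section \ref{sec:L4} introduces the $L^4$ norm. Section \ref{sec:outline} reduces Theorems \ref{thm:semisimple} and \ref{thm:general} to three statements, which are proved in reverse order in Sections \ref{sec:gelfand}--\ref{sec:integrate}. Section \ref{sec:finite} proves Theorem \ref{thm:finite} and its corollary, and Section \ref{sec:examples} proves Theorem \ref{thm:sharp}.

Haar measure is left invariant, $e$ is the identity of $G$, and $\|\cdot\|$ is the norm of $\H$. Constants $C$ may change from line to line. We assume that a product has a unit only where we say so.

\section{The $L^4$ norm}\label{sec:L4}

Let $\H$ carry a product. As in \cite[Section 10]{Adve}, set $\|a\|_4=\|a^2\|^{1/2}$ for $a\in\D$. Crossing gives
\begin{equation}\label{eq:CS}
\|ab\|^2=\ip{a^2}{b^2}\le\|a\|_4^2\|b\|_4^2.
\end{equation}
Expanding $(a+b)^2$ shows that $\|\cdot\|_4$ is a seminorm. Let $E$ be the completion of $\D$ for the norm $\|a\|+\|a\|_4$. By \eqref{eq:CS}, the product extends to a continuous map $E\times E\to\H$.

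The natural map $\iota\colon E\to\H$ is injective. Indeed, if $\iota a=0$, then $\ip{a^2}{b}=\ip{ab}{\iota a}=0$ for all $b\in\D$, so $\|a\|_4=0$. We therefore regard $E$ as a subspace of $\H$. The symmetries in Definition \ref{def:product} hold on $E$ by continuity.

\section{Outline of proof of the converse theorem}\label{sec:outline}

The proof has three steps. The first passes from $\g$ to $G$.

\begin{thm}[Integrated product rule]\label{thm:integrate}
For any equivariant product, $G$ preserves $E$ and acts on it strongly continuously by isometries. Moreover $g(ab)=(ga)(gb)$ for $a,b\in E$.
\end{thm}

In particular $\pi(\varphi)E\subseteq E$ for $\varphi\in C_c(G)$. The main consequence is that
\begin{equation}\label{eq:pos}
\ip{g(h^2)}{f^2}=\|(gh)f\|^2\ge0\qquad(f,h\in E,\ g\in G).
\end{equation}
So the matrix coefficient of $f^2$ can be integrated against a random walk without cancellation. Since the walk returns near $e$ often enough, a fixed proportion of the smoothed vector $\pi(\varphi)f^2$ must lie in the finite-dimensional part of the spectrum provided by (iii). This yields the second step.

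\begin{thm}[$L^\infty$ bound]\label{thm:Linfty}
Let $\H$ carry an equivariant product. Assume that (iii) holds, or that $\pi(\varphi_0)\H\subseteq E$ for some test density $\varphi_0$. Then for every compact $S\subseteq G$ there is $C_S$ such that
\begin{equation}\label{eq:Linfty}
\|(\pi(\chi)h)f\|\le C_S\|\chi\|_\infty\|h\|\,\|f\|
\end{equation}
for all $f,h\in E$ and all $\chi\in C_c(G)$ supported in $S$.
\end{thm}

The third step constructs the space.

\begin{thm}[Reconstruction]\label{thm:reconstruct}
A multiplicative representation satisfying \eqref{eq:Linfty} is homogeneous.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:general} assuming Theorems \ref{thm:integrate}--\ref{thm:reconstruct}]
The three theorems give (iii)$\Rightarrow$(i) and the last assertion. For (ii)$\Rightarrow$(iii), let $m$ be given by a test density.

The implication (i)$\Rightarrow$(ii) is classical. Let $Y=H\backslash G$, and choose a compact $\Omega\subseteq G$ with $y\Omega=Y$ for all $y$. For compact $S$ and any $y,y'\in Y$,
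\[
\int_S|f(yg)|\,dg\le\int_{\Omega^{-1}S}|f(y'g)|\,dg.
\]
Averaging over $y'$ gives $\|\pi(\chi)f\|_\infty\le C\|\chi\|_\infty\|f\|$ for $\chi$ supported in $S$. Apply this to $\varphi$ and to $\varphi(g^{-1}\cdot)-\varphi$, and use Arzel\`a--Ascoli.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semisimple}]
The heat kernel of $L$ at time $1$ is a symmetric probability measure on $G$ that acts as $e^{-L}$ in every unitary representation \cite[Section 8]{Nelson}. Let $m$ be its average over $K$ on both sides. Then
\begin{equation}\label{eq:heat}
\pi(m)=e^{-\Delta}\text{ on }\H^K,\qquad\pi(m)=0\text{ on }(\H^K)^\perp,\qquad\|\lambda_G(m)\|=e^{-\lambda_*}.
\end{equation}
The hypothesis gives $\|\pi(m)\|_{\ess}\le e^{-\lambda_*-\varepsilon}$, so Theorem \ref{thm:general} applies. If $G$ has no compact factors, the Borel density theorem \cite{Borel} says that the Lie algebra of a closed subgroup of finite covolume is an ideal. So for simple noncompact $G$, either $H=G$ or $H$ is discrete.
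\end{proof}

\section{$L^\infty$ bound $\implies$ Converse theorem}\label{sec:gelfand}

\subsection{The algebra of multiplication operators}\label{subsec:algebra}

Assume that an equivariant product satisfies \eqref{eq:Linfty}. Let $B$ be the span of the vectors $\pi(\chi)h$ with $\chi\in C_c(G)$ and $h\in E$. It is $G$-invariant, and it is dense in $E$ by Theorem \ref{thm:integrate}.

For $b\in B$, multiplication by $b$ extends to a bounded self-adjoint operator $M_b$ on $\H$. These operators commute, since $\ip{b'f}{bf'}=\ip{bf}{b'f'}$ for $f,f'\in E$. We have $gM_bg^{-1}=M_{gb}$. This depends continuously on $g$ in operator norm, by \eqref{eq:Linfty} applied to $\chi(g^{-1}\cdot)-\chi$.

Let $\A$ be the norm-closed real algebra generated by the $M_b$. By Gelfand duality, $\A\simeq C_0(Y)$ for a locally compact Hausdorff space $Y$. Since $g\mapsto gFg^{-1}$ is norm-continuous for each $F\in\A$, the induced action of $G$ on $Y$ is continuous.

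\subsection{Transitivity}

\begin{proof}[Proof of Theorem \ref{thm:reconstruct}]
Now $\one\in B$, so $\A$ is unital and $Y$ is compact. The state $F\mapsto\ip{F\one}{\one}$ defines an invariant Radon probability measure $\nu$ on $Y$. If $F\one=0$, then $Fb=M_bF\one=0$ for all $b\in B$, so $F=0$. Hence $\nu$ has full support.

The map $F\mapsto F\one$ extends to an equivariant isometry $L^2(Y,\nu)\to\H$. It is onto because its image contains $B$, and we use it to identify the two spaces. An element $b\in B$ is then the continuous function $M_b$, and $bb'=M_bM_{b'}\one$ is the pointwise product. Approximating in $E$ and passing to subsequences that converge almost everywhere, we see that the product is pointwise on all of $E$.

Let $\varphi$ be a test density with support $S$. By \eqref{eq:Linfty} and density, $\pi(\varphi)$ is bounded from $L^2(Y,\nu)$ to $C(Y)$. As $\nu$ has full support, this means that
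\[
\Big|\int_G\varphi(g)F(g^{-1}y)\,dg\Big|\le C\|F\|_{L^2(\nu)}
\]
for all $F\in C(Y)$ and \emph{every} $y\in Y$. Apply this to functions $0\le F\le1$ that equal $1$ on the compact set $S^{-1}y$. Outer regularity gives $\nu(S^{-1}y)\ge C^{-2}$.

Thus every orbit has positive measure. An orbit is $\sigma$-compact, and its indicator function lies in $\H^G=\R\one$, so it has measure $1$. There is therefore only one orbit. Since $G$ is $\sigma$-compact and $Y$ is compact Hausdorff, the open mapping theorem gives $Y\simeq H\backslash G$ with $H$ closed and cocompact.
\end{proof}

\section{Positivity $\implies$ $L^\infty$ bound}\label{sec:positivity}

\subsection{Positive vectors}

Call $u\in\H$ \emph{positive} if $\ip{gu}{u}\ge0$ for all $g\in G$. By \eqref{eq:pos}, squares are positive. If $u$ is positive and $\varphi\ge0$, then $\pi(\varphi)u$ is positive. The next lemma is in the spirit of Wiener's majorant argument for functions with nonnegative Fourier coefficients.

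\begin{lem}[Harnack inequality]\label{lem:harnack}
Let $\varphi$ be a test density and $P=\pi(\varphi)$. For each compact $S$ there is $C$ such that
\[
\|\pi(\chi)u\|\le C\|\chi\|_\infty\|Pu\|
\]
for all positive $u$ and all $\chi\in C_c(G)$ supported in $S$. Moreover, there is a neighborhood $U$ of $e$ such that $\ip{gPu}{Pu}\ge\frac12\|Pu\|^2$ for all $g\in U$ and all positive $u$.
\end{lem}

\begin{proof}
We have $\|\pi(\chi)u\|^2=\iint\chi(g)\chi(g')\ip{gu}{g'u}\,dg\,dg'$, and the kernel is nonnegative. So $|\chi|\le\chi'$ implies $\|\pi(\chi)u\|\le\|\pi(\chi')u\|$. By compactness, there is a finite sum $\sum c_i\varphi(g_i^{-1}\cdot)$ with $c_i>0$ that is at least $1$ on $S$. Therefore
\[
\|\pi(\chi)u\|\le\|\chi\|_\infty\Big\|\sum c_i\,g_iPu\Big\|\le\|\chi\|_\infty\Big(\sum c_i\Big)\|Pu\|.
\]
Taking $\chi=\varphi(g^{-1}\cdot)-\varphi$ gives $\|gPu-Pu\|\le\|Pu\|$ for $g$ in a neighborhood of $e$ independent of $u$. This is the second assertion.
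\end{proof}

The following estimate is due to Kesten \cite{Kesten} for discrete groups and to Berg and Christensen \cite{BC} in general. We include its short proof.

\begin{lem}[Return probabilities]\label{lem:return}
Let $m$ be a symmetric probability measure, $0<r<\|\lambda_G(m)\|$, and $U$ a neighborhood of $e$. There is $c>0$ such that $m^{*2t}(U)\ge cr^{2t}$ for all integers $t\geq1$.
\end{lem}

\begin{proof}
Write $T=\lambda_G(m)$. Choose a nonnegative unit vector $\xi\in C_c(G)$ with $\|T\xi\|\ge r$. By the spectral theorem and Jensen's inequality, $\|T^t\xi\|\ge r^t$. Choose a nonnegative unit vector $\eta\in C_c(G)$ whose support $S$ satisfies $SS^{-1}\subseteq U$. Then $\xi$ is dominated by a finite linear combination of right translates of $\eta$. Right translations are bounded and commute with $T$, so $\|T^t\xi\|\le C\|T^t\eta\|$. Finally,
\[
\|T^t\eta\|^2=\int\ip{\lambda_G(g)\eta}{\eta}\,dm^{*2t}(g)\le m^{*2t}(U).\qedhere
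\]
\end{proof}

Comparing a nonnegative matrix coefficient with return probabilities is a standard method for bounding the norms of averaging operators from below; compare \cite[Lemma 2.3]{Shalom} and \cite{PP}. Lemma \ref{lem:harnack} makes the comparison uniform.

\begin{prop}[Concentration in finitely many dimensions]\label{prop:concentration}
Assume (iii), and let $P=\pi(\varphi)$ for a test density $\varphi$. There are an orthogonal projection $\Pi$ of finite rank and a constant $C$ such that $\|Pu\|\le C\|\Pi Pu\|$ for all positive $u$.
\end{prop}

\begin{proof}
Choose $\|\pi(m)\|_{\ess}<s<r<\|\lambda_G(m)\|$. The spectral projection $\Pi$ of $\pi(m)$ for the complement of $[-s,s]$ has finite rank. Put $w=Pu$. Since $w$ is positive, Lemmas \ref{lem:harnack} and \ref{lem:return} give
\[
\tfrac12cr^{2t}\|w\|^2\le\int\ip{gw}{w}\,dm^{*2t}(g)=\|\pi(m)^tw\|^2\le\|\Pi w\|^2+s^{2t}\|w\|^2.
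\]
Now fix $t$ with $s^{2t}\le\frac14cr^{2t}$.
\end{proof}

\subsection{Proof of the $L^\infty$ bound}

Let $\varphi$ be a test density and $P=\pi(\varphi)$. For $f,h\in E$, convexity and \eqref{eq:pos} give
\begin{equation}\label{eq:jensen}
\|(Ph)f\|^2\le\Big(\int\varphi(g)\|(gh)f\|\,dg\Big)^2\le\int\varphi(g)\|(gh)f\|^2\,dg=\ip{h^2}{P(f^2)}.
\end{equation}

\begin{prop}\label{prop:L1L2}
Under either hypothesis of Theorem \ref{thm:Linfty}, for each test density $\varphi$ there is $C$ such that $\|\pi(\varphi)(f^2)\|\le C\|f\|^2$ for all $f\in E$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:harnack} it suffices to treat one $\varphi$, and under the second hypothesis we take $\varphi=\varphi_0$. Put $P=\pi(\varphi)$ and $w=P(f^2)$, and assume $w\ne0$. For $h\in E$, \eqref{eq:jensen} gives
\[
\ip{w}{h}=\ip{(Ph)f}{f}\le\|h\|_4\,\|w\|^{1/2}\,\|f\|.
\]
So it is enough to find $h\in E$ with $\ip{w}{h}\ge\|w\|$ and $\|h\|_4\le C$, where $C$ is independent of $f$.

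Assume (iii). By Proposition \ref{prop:concentration}, $\|w\|\le C_1\sum_{i=1}^k|\ip{w}{v_i}|$ for fixed vectors $v_1,\dots,v_k$. Fix $h_i\in E$ with $\|h_i-v_i\|\le1/(2kC_1)$. Then $\|w\|\le2C_1\sum|\ip{w}{h_i}|$, and $h=2C_1\sum\pm h_i$ works for a suitable choice of signs.

Assume instead that $P\H\subseteq E$. Then $P\colon\H\to E$ is bounded, by the closed graph theorem. Lemma \ref{lem:harnack} for the test density $\varphi*\varphi$ gives $\|w\|\le C_1\|Pw\|$. So $h=C_1^2P^2w/\|w\|$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Linfty}]
Choose a test density $\varphi$ that is positive on $S\cup\{e\}$. Then $\varphi*\varphi$ is positive on $S$, so $|\chi|\le C\|\chi\|_\infty\,\varphi*\varphi$. By \eqref{eq:jensen} for $\varphi*\varphi$,
\[
\|(\pi(\chi)h)f\|\le C\|\chi\|_\infty\int(\varphi*\varphi)(g)\|(gh)f\|\,dg\le C\|\chi\|_\infty\ip{\pi(\varphi)(h^2)}{\pi(\varphi)(f^2)}^{1/2}.
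\]
Apply Proposition \ref{prop:L1L2} to $h$ and to $f$.
\end{proof}

\section{Integrating the product rule}\label{sec:integrate}

\subsection{Globally equivariant products}

\begin{proof}[Proof of Theorem \ref{thm:integrate} under (E1)]
Each $g$ is an isometry of $\D$ for the norm of $E$, so only continuity needs proof. Let $a\in\D$ and $g\to e$. Then $\|(ga)a\|^2=\ip{g(a^2)}{a^2}\to\|a^2\|^2$, and $\ip{(ga)a}{b}=\ip{ga}{ab}\to\ip{a^2}{b}$ for $b\in\D$. Hence $(ga)a\to a^2$ in norm, and
\[
(ga-a)^2=g(a^2)-2(ga)a+a^2\to0.\qedhere
\]
\end{proof}

\subsection{Derivative bounds in $L^4$}

Now assume (E2). Choose $c_0\ge1$ such that each $[L,X_i]$ is a linear combination of words of length $2$ whose coefficients have absolute values summing to at most $c_0$. If $|W|=n$, then $[L,W]$ is a combination of words of length $n+1$ for which this sum is at most $c_0n$. Let $v\in\D$ satisfy $Lv=\mu v$, and put
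\[
\alpha_n=\max_{|W|=n}\|Wv\|_4,\qquad\beta_n=\max_{|W|=n}\|Wv\|.
\]
The first lemma is standard \cite{Nelson}.

\begin{lem}\label{lem:core}
We have $\beta_{n+1}\le(c_0n+\sqrt\mu)\beta_n$. The space $\D$ is a core for every $X\in\g$.
\end{lem}

\begin{proof}
If $h=Wv$ with $|W|=n$, then $\sum_i\|X_ih\|^2=\ip{Lh}{h}\le\mu\beta_n^2+c_0n\beta_{n+1}\beta_n$. So $\beta_{n+1}^2$ obeys the same bound, which gives the first claim. Thus $\D$ is a dense $X$-invariant space of analytic vectors for $X$, and such a space is a core by Nelson's theorem.
\end{proof}

By (E2) and Lemma \ref{lem:core}, $ab$ lies in the domain of $X$ for $a,b\in\D$, and
\begin{equation}\label{eq:leibniz}
X(ab)=(Xa)b+a(Xb).
\end{equation}
Consequently the symmetric form $Q(a,b,c,d)=\ip{ab}{cd}$ is $\g$-invariant. In other words, we may integrate by parts in $Q$. This is all that the next proof uses; it resembles the usual proof of the Gagliardo--Nirenberg inequality.

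\begin{lem}[Bernstein inequality in $L^4$]\label{lem:bernstein}
For $n\ge1$ we have $\alpha_n\le(3c_0n+\sqrt{3\mu})\,\alpha_{n-1}$.
\end{lem}

\begin{proof}
Choose $h=Wv$ with $|W|=n$ and $\|h\|_4=\alpha_n$. Write $h=X_jf$ with $\|f\|_4\le\alpha_{n-1}$, and put $Z^2=\sum_i\|h(X_ih)\|^2$. Integrating by parts and using \eqref{eq:CS},
\begin{equation}\label{eq:b1}
\alpha_n^4=Q(X_jf,h,h,h)=-3\ip{fh}{h(X_jh)}\le3\alpha_{n-1}\alpha_nZ.
\end{equation}
Another integration by parts gives
\[
3Z^2=Q(h,h,h,Lh)=\mu\alpha_n^4+Q(h,h,h,[L,W]v).
\]
Each word in $[L,W]$ contributes a vector $X_iw$ with $\|w\|_4\le\alpha_n$, and
\[
|Q(h,h,h,X_iw)|=3|\ip{h(X_ih)}{hw}|\le3Z\alpha_n^2.
\]
Hence $3Z^2\le\mu\alpha_n^4+3c_0nZ\alpha_n^2$, so $Z\le(c_0n+\sqrt{\mu/3})\,\alpha_n^2$. Insert this into \eqref{eq:b1}.
\end{proof}

\subsection{Exponentiation}

Let $\mathcal N$ be the set of $X=\sum x_iX_i$ with $\sum|x_i|\le1/(12c_0)$. It does not depend on the eigenvalue $\mu$. Let $p\in\mathfrak U(\g)$ and $\mu\le\Lambda$. By Lemma \ref{lem:bernstein}, for $X\in\mathcal N$ the quantity $\|X^kpv\|_4/k!$ is at most $4^{-k}\|v\|_4$ times a polynomial in $k$. Hence
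\begin{equation}\label{eq:analytic}
\|X^kpv\|_4\le C(p,\Lambda)\,2^{-k}k!\,\|v\|_4\qquad(X\in\mathcal N,\ k\ge0).
\end{equation}
By Lemma \ref{lem:core}, the same holds for $\|\cdot\|$. Write $T_d=\sum_{k\le d}X^k/k!$.

\begin{lem}\label{lem:taylor}
Let $v,v'\in\D$ be eigenvectors of $L$ with eigenvalues at most $\Lambda$, and let $a=pv$ and $b=p'v'$ with $p,p'\in\mathfrak U(\g)$. For $X\in\mathcal N$,
\[
\|e^X(ab)-(T_da)(T_db)\|\le C(p,p',\Lambda)\,(d+2)\,2^{-d}\,\|v\|_4\|v'\|_4.
\]
\end{lem}

\begin{proof}
By \eqref{eq:CS} and \eqref{eq:analytic}, the term $(X^ka)(X^lb)/(k!\,l!)$ has norm at most $C2^{-k-l}\|v\|_4\|v'\|_4$. Taylor's formula gives $\|e^X(ab)-T_d(ab)\|\le\|X^{d+1}(ab)\|/(d+1)!$. By \eqref{eq:leibniz}, the vector $X^{d+1}(ab)/(d+1)!$ is the sum of the terms with $k+l=d+1$. Likewise $(T_da)(T_db)-T_d(ab)$ is the sum of the terms with $k,l\le d<k+l$. Add these bounds.
\end{proof}

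\begin{proof}[Proof of Theorem \ref{thm:integrate} under (E2)]
Let $X\in\mathcal N$ and $a,b\in\D$. By \eqref{eq:analytic}, $T_da$ converges in $E$, and its limit in $\H$ is $e^Xa$. So $e^Xa\in E$, and the same series shows that $e^Xa\to a$ in $E$ as $X\to0$. Lemma \ref{lem:taylor} gives $e^X(ab)=(e^Xa)(e^Xb)$. In particular $e^X\colon\D\to E$ is isometric, so $e^X$ preserves $E$ and respects the product on $E$. The elements $e^X$ with $X\in\mathcal N$ form a symmetric neighborhood of $e$, which generates $G$.
\end{proof}

This completes the proofs of Theorems \ref{thm:semisimple} and \ref{thm:general}.

\begin{rem}[Finite level]\label{rem:finite}
For fixed $n$, or fixed $p,p',d$, the proofs of Lemmas \ref{lem:bernstein} and \ref{lem:taylor} use crossing and \eqref{eq:leibniz} only for vectors $Wv$ and $Wv'$ with $|W|$ bounded. Both lemmas therefore hold, with the same constants, for $v=\psi_i$ and $v'=\psi_j$ in any solution of sufficiently high level. There \eqref{eq:leibniz} follows from \eqref{B2}, because $\H^{\fin}$ is a core.
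\end{rem}

\section{Solutions of finite level}\label{sec:finite}

The difficulty in Theorem \ref{thm:finite} is that the $L^4$ norms of the $\psi_i$ might be unbounded as $n\to\infty$. We will rescale the product, which could destroy the unit in the limit. The following lemma shows that it does not.

\subsection{Products without a unit}

\begin{lem}\label{lem:nounit}
Suppose that $\H$ satisfies (iii) and carries an equivariant product that is not identically zero. Then $\ip{a^2}{z}\ne0$ for some $a\in\D$ and $z\in\H^G$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:Linfty}, we have the algebra $\A\simeq C_0(Y)$ of Subsection \ref{subsec:algebra}, and $Y$ is nonempty. For $F,F'\ge0$ in $\A$ and $b,b'\in B$, commutativity gives
\begin{equation}\label{eq:Fb}
\ip{F(b^2)}{F'(b'^2)}=\ip{FF'(bb')}{bb'}\ge0.
\end{equation}
Thus each $F(b^2)$ with $F\geq0$ is a positive vector. If $F\ne0$, then $F(b^2)\ne0$ for some $b$. Otherwise polarization would give $FM_b=0$ for all $b$, and hence $F=0$.

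We claim that $Y$ is compact. Suppose not, and let $P=\pi(\varphi)$ for a test density with support $S$. Inductively choose nonempty relatively compact open sets $O_j\subseteq Y$ such that the $SO_j$ are disjoint. Choose $u_j=F_j(b_j^2)\ne0$ with $F_j\ge0$ supported in $O_j$. The vectors $Pu_j$ are nonzero by Lemma \ref{lem:harnack} and pairwise orthogonal by \eqref{eq:Fb}. So $\|\Pi Pu_j\|/\|Pu_j\|\to0$ for every $\Pi$ of finite rank. This contradicts Proposition \ref{prop:concentration}.

Hence $\A$ has a unit $q$, which is a nonzero projection commuting with $G$. By compactness, some finite sum $F=\sum M_{b_i}^2$ is invertible in $\A$. Put $z=F^{-1}\sum b_i^2\in q\H$. For $b\in B$ we have $M_b(b_i^2)=M_{b_i}^2b$, so $M_bz=qb$. It follows that $M_b(gz)=gM_{g^{-1}b}z=qb$ for all $g$. Thus $gz-z\in q\H$ is annihilated by $\A$, and so $gz=z$. Finally $\ip{b^2}{z}=\|qb\|^2$ is nonzero for some $b\in B$. Approximate this $b$ in $E$ by an element of $\D$.
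\end{proof}

\subsection{A priori bounds}

Let $\H_n$ be as in Theorem \ref{thm:finite}. Pass to a subsequence along which each $\mu_i(\H_n)$ has a limit $\mu_i\in[0,\infty]$, and put $J=\{i:\mu_i<\infty\}$. Since $L\ge\Delta_K$, only finitely many $K$-types occur below a given eigenvalue. So we may also assume that the $K$-type of $\psi_i$ is eventually constant for each $i\in J$.

In case (a), fix $\varepsilon>0$ with $\lambda_1(\H_n)\ge\lambda_*+\varepsilon$ for all $n$. In case (b), take $\varepsilon=1$. Let $\Pi_n$ be the projection onto the vectors of $\H_n^K$ with $\Delta<\lambda_*+\varepsilon$. For $k\in J$ and large $n$, put $u_k=\sum_{i\le k}\psi_i^2\in\H_n$. By crossing,
\begin{equation}\label{eq:uk}
\|u_k\|^2=\sum_{i,j\le k}\|\psi_i\psi_j\|^2\ge\max_{i\le k}\|\psi_i\|_4^4,\qquad\|u_k\|\ge\ip{u_k}{\one}=k+1.
\end{equation}

\begin{prop}\label{prop:apriori}
For each $\Lambda$ there is $C_\Lambda$ such that, whenever $\mu_k<\Lambda$ and $n$ is sufficiently large,
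\[
\|u_k\|^2\le C_\Lambda R_n,\qquad\text{where}\quad R_n=\sum_{i,j\le k}\|\Pi_n(\psi_i\psi_j)\|^2.
\]
\end{prop}

\begin{proof}
Define $\Phi_n(g)=\|u_k\|^{-2}\sum_{i,j\le k}\ip{g(\psi_i\psi_j)}{\psi_i\psi_j}$, so that $|\Phi_n|\le\Phi_n(e)=1$.

We first show that $\liminf_n\Phi_n(g)\ge0$ for each $g$. Write $g$ as a product of exponentials of elements of $\mathcal N$, and let $\delta>0$. Apply Lemma \ref{lem:taylor} and Remark \ref{rem:finite} once for each factor. This gives $p\in\mathfrak U(\g)$, independent of $n$, such that
\[
\|g(\psi_i\psi_j)-(p\psi_i)(p\psi_j)\|\le\delta\|\psi_i\|_4\|\psi_j\|_4\qquad(i,j\le k)
\]
for large $n$. By crossing, $\sum_{i,j}\ip{(p\psi_i)(p\psi_j)}{\psi_i\psi_j}=\|\sum_i(p\psi_i)\psi_i\|^2\ge0$. So \eqref{eq:uk} gives $\Phi_n(g)\ge-\delta(k+1)^2$, as required.

Next we bound $\Phi_n$ from below near $e$. Apply the $X_l$-invariance of $Q$ to $Q(\psi_i,\psi_i,\psi_j,X_l\psi_j)$, and sum over $l$ and over $i,j\le k$. The result is
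\[
\sum_{l,i,j}\|\psi_i(X_l\psi_j)\|^2+2\sum_l\Big\|\sum_i\psi_i(X_l\psi_i)\Big\|^2=\sum_{i,j}\mu_j(\H_n)\|\psi_i\psi_j\|^2\le\Lambda\|u_k\|^2.
\]
By \eqref{eq:leibniz}, $\sum_{l,i,j}\|X_l(\psi_i\psi_j)\|^2\le4\Lambda\|u_k\|^2$. Since $\|e^Xw-w\|\le\|Xw\|$, we get $1-\Phi_n(e^X)\le2\Lambda\sum x_l^2$ for $X=\sum x_lX_l$. So $\Phi_n\ge\frac12$ on a neighborhood $U$ of $e$ that depends only on $\Lambda$.

Finally, let $m$ be the measure in \eqref{eq:heat} and $s=e^{-\lambda_*-\varepsilon}$. Then $\int\Phi_n\,dm^{*2t}\le R_n/\|u_k\|^2+s^{2t}$. Fatou's lemma gives
\[
\tfrac12m^{*2t}(U)\le\liminf_nR_n/\|u_k\|^2+s^{2t}.
\]
By Lemma \ref{lem:return}, there is $t$ independent of $k$ with $\frac12m^{*2t}(U)>s^{2t}$.
\end{proof}

In case (a), $\Pi_n$ is the projection onto $\one$, so $R_n=k+1$. Proposition \ref{prop:apriori} and \eqref{eq:uk} give $k+1\le C_\Lambda$ whenever $\mu_k<\Lambda$. Hence $\mu_i\to\infty$ as $i\to\infty$. In case (b) this holds by assumption.

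Let $k_0$ be the largest index with $\mu_{k_0}\le\lambda_*+\varepsilon$, and put $\sigma_n=\|u_{k_0}\|\ge1$. For large $n$, the range of $\Pi_n$ lies in the span of $\psi_0,\dots,\psi_{k_0}$. By Bessel's inequality,
\[
R_n\le\sum_{l\le k_0}\sum_{i,j\le k}\ip{\psi_l\psi_i}{\psi_j}^2\le\sum_{l\le k_0}\sum_{i\le k}\|\psi_l\psi_i\|^2=\ip{u_{k_0}}{u_k}\le\sigma_n\|u_k\|.
\]
So $\|u_k\|\le C_\Lambda\sigma_n$. By \eqref{eq:uk} and Lemma \ref{lem:bernstein}, for each fixed $i\in J$ and $p\in\mathfrak U(\g)$,
\begin{equation}\label{eq:relative}
\|p\psi_i\|_4^2=O(\sigma_n)\qquad\text{in }\H_n\text{ as }n\to\infty.
\end{equation}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Use the adapted bases to view each $\H_n$ as a subspace of $\ell^2(\mathbf Z_{\ge0})$, and put $\H=\ell^2(J)$. We write $\psi_i^{(n)}$ for $\psi_i$ regarded as an element of $\H_n$. Limits are taken along a fixed free ultrafilter.

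Call a sequence $v_n\in\H_n$ \emph{tame} if $\|v_n\|$ and all $\|X_lv_n\|$ are bounded for large $n$. We have $\sum_i\mu_i(\H_n)\ip{v_n}{\psi_i}^2\le\sum_l\|X_lv_n\|^2$ and $\mu_i\to\infty$. So a tame sequence converges in norm to an element of $\H$.

\emph{The representation.} For $i\in J$ and $g\in G$, the sequence $g\psi_i^{(n)}$ is tame. Define $g\psi_i$ to be its limit. This defines an isometry $g$ of $\H$, and $v_n\to v\in\H$ implies $gv_n\to gv$. We thus get a representation of $G$. It is continuous because $\|e^Xv-v\|\le\|Xv\|$ in each $\H_n$.

For $p\in\mathfrak U(\g)$, the sequence $p\psi_i^{(n)}$ is tame by Lemma \ref{lem:core}. Passing to the limit in $\|e^{tX}v-v-tXv\|\le\frac12t^2\|X^2v\|$, we find that $\psi_i$ is smooth and $p\psi_i=\lim p\psi_i^{(n)}$. So $L\psi_i=\mu_i\psi_i$, and $\psi_i$ has the limiting $K$-type. Hence $\H$ has discrete spectrum and satisfies (iii). Since $\inf_n\lambda_1(\H_n)>0$, we have $\H^G=\R\one$.

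\emph{The product.} Write $a\in\H^{\fin}$ as a finite sum $\sum p_i\psi_i$, put $a_n=\sum p_i\psi_i^{(n)}$, and do the same for $b$. By \eqref{eq:relative} and \eqref{eq:leibniz}, the sequence $\sigma_n^{-1}a_nb_n$ is tame. Let $a\star b$ be its limit. For $k\in J$,
\[
\ip{a\star b}{\psi_k}=\ip{a}{\lim\sigma_n^{-1}b_n\psi_k^{(n)}}.
\]
So $a\star b$ does not depend on the expression chosen for $a$, nor, by symmetry, on that chosen for $b$. The identities in Definition \ref{def:product} and (E2) pass to the limit, so $\star$ is an equivariant product. It is nonzero, because $\sum_{i\le k_0}\psi_i\star\psi_i$ has norm $1$.

\emph{The unit.} By Lemma \ref{lem:nounit} there is $a$ with
\[
0\ne\ip{a\star a}{\one}=\lim\sigma_n^{-1}\|a_n\|^2.
\]
Therefore $\sigma=\lim\sigma_n$ is finite. The product $ab=\sigma\,(a\star b)=\lim a_nb_n$ makes $\H$ a multiplicative representation, which is homogeneous by Theorem \ref{thm:semisimple}. The countably many numbers in the statement converge along the ultrafilter, and hence along a subsequence.
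\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bounds}]
A homogeneous representation gives a solution of every level. This proves one direction of (1), and shows that $b_n\ge b$ in (2). For the other direction of (1), apply case (b) of Theorem \ref{thm:finite} with $\H_n=\H$. The limit has the same matrices $A^X$, so it is isomorphic to $\H$.

In (2), the sequence $b_n$ is decreasing. If its limit exceeds $b$, there are $b'>b$ and admissible solutions $\H_n$ of level $n$ with $\lambda_1(\H_n)\ge b'>\frac14$. Case (a) gives a homogeneous limit with $\lambda_1\ge b'$.

We check that the discrete series multiplicities are preserved. On vectors of weight $\pm k$, $k\geq 1$, we have $L=\Delta+2k^2$. The discrete series of lowest weight $k$ has Casimir eigenvalue $-k(k-1)$, so it contributes the eigenvalue $k^2+k$. Every other irreducible in $\H_n$ contributes at least $k^2+k+\frac14$. Since eigenvalues and $K$-types converge, the multiplicity of $k^2+k$ in these weights is eventually that of the limit.

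The limit is therefore nontrivial, so it is $L^2(\Gamma\backslash G)$ for a cocompact lattice $\Gamma$. It obeys the prescription, because the discrete series multiplicities determine the topological type by Riemann--Roch \cite[Section 1.3]{Adve}. This contradicts $b'>b$.
\end{proof}

\section{Counterexamples at the threshold}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
We use the Fock space model of the Poisson process \cite{HP}, with an intensity that is not a measure. The Motzkin polynomial
\[
M(x,y,z)=x^4y^2+x^2y^4+z^6-3x^2y^2z^2
\]
is nonnegative on $\R^3$. By \cite{BCJ,Schmudgen}, there is a linear functional $\omega$ on $\R[x,y]$ with $\omega(p^2)\ge0$ for all $p$ and $\omega(M(x,y,1))<0$.

Let $t>0$. On the commutative algebra $\mathcal B=C_c(G)\otimes\R[x,y]$, define $\kappa(f\otimes p)=t\,\omega(p)\int f\,dg$. The form $\kappa(bb')$ is positive semidefinite, and its null space is an ideal. Let $\mathcal F$ be the algebraic symmetric Fock space over the quotient, with vacuum $\one$. For $b\in\mathcal B$ put
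\[
N(b)=a^*(b)+a(b)+d\Gamma(b)+\kappa(b).
\]
Here $a^*$ and $a$ are the creation and annihilation operators, and $d\Gamma(b)$ is the derivation extending multiplication by $b$. The nonzero commutators are
\[
[a(b),a^*(b')]=\kappa(bb'),\qquad[d\Gamma(b),a^*(b')]=a^*(bb'),\qquad[a(b),d\Gamma(b')]=a(bb').
\]
All are symmetric in $b$ and $b'$, so the symmetric operators $N(b)$ commute. Let $\mathcal R$ be the unital algebra they generate, let $\D=\mathcal R\one$, and let $\H$ be the completion of $\D$. Then $(R\one)(R'\one)=RR'\one$ is a well-defined product, and it satisfies (E1) for the action by left translation.

By Fell's absorption principle, $\one^\perp$ lies in a multiple of $\lambda_G$. As $G$ is noncompact, $\H^G=\R\one$. So $\H$ is a multiplicative representation.

The vacuum expectation of $N(b_1)\cdots N(b_6)$ is a polynomial in $t$ without constant term. Its linear term comes from $a(b_1)\,d\Gamma(b_2)\cdots d\Gamma(b_5)\,a^*(b_6)$ and equals $\kappa(b_1\cdots b_6)$. Thus for nonzero $f\in C_c(G)$,
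\[
\ip{M\big(N(f\otimes x),N(f\otimes y),N(f\otimes1)\big)\one}{\one}=t\,\omega(M(x,y,1))\int f^6\,dg+O(t^2).
\]
This is negative for small $t$. If $\H$ were $L^2$ of a probability space with the pointwise product, the left side would be the integral of a nonnegative function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
For every $\delta>0$, every closed hyperbolic surface has connected covers of arbitrarily large degree with no new Laplace eigenvalue below $\frac14-\delta$ \cite{MPvH}. Iterating with $\delta\to0$, we get cocompact lattices $\Gamma_0\supsetneq\Gamma_1\supsetneq\cdots$ for which only finitely many eigenvalues below any $\frac14-\delta$ appear in the whole tower.

Following \cite[Remark 1.30]{Adve}, let $\H$ be the completion of $\bigcup_jL^2(\Gamma_j\backslash G)$, with $\D=\bigcup_jL^2(\Gamma_j\backslash G)^{\fin}$. Products of vectors in $\D$ are taken pointwise at a finite stage. This is a multiplicative representation with countable spectrum, and $\Delta$ has no essential spectrum below $\frac14$ on $\H^K$. The genus tends to infinity along the tower, so the discrete series occur with infinite multiplicity. Hence $\H$ is not homogeneous.
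\end{proof}

\end{document}
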